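\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[totalheight=22 true cm, totalwidth=14 true cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{open}[thm]{Open question}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\cO{{\mathcal O}}
\def\cR{{\mathcal R}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\la{\lambda}
\def\ep{\varepsilon}
\def\vp{\varphi}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\title[Lower order terms and real analytic solvability]{Lower order terms and real analytic solvability on arbitrary open sets}
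\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a partial differential operator with constant coefficients is surjective on the real analytic functions on an open subset of $\R^n$ if and only if its principal part is. H\"ormander obtained this in 1973 for convex sets. Here nothing is assumed on the open set, the dimension or the characteristics. More generally, the surjectivity of a system depends only on the asymptotic cone of its characteristic variety, and it is inherited by systems with a smaller cone. The proof combines an algebraic construction of approximate intertwining operators with a vanishing theorem for the derived projective limit of the solution spaces.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

De Giorgi and Cattabriga \cite{DC} showed that every non-zero differential operator with constant coefficients is surjective on the space $A(\R^2)$ of real analytic functions. Piccinini \cite{Pi} showed that this fails in three variables. For a convex open set $\Omega\subset\R^n$, H\"ormander \cite{Ho} characterized the operators which are surjective on $A(\Omega)$ by a Phragm\'en--Lindel\"of condition on the zero set of the principal part. It follows that, on convex sets, lower order terms have no influence on surjectivity. Andreotti and Nacinovich \cite{AN} extended his theory to systems.

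These results rest on Fourier analysis and require convexity. For non-convex sets, sufficient conditions were given by Kawai \cite{Kaw} and Kaneko \cite{Kan}, and the general theory is due to Langenbruch. He proved that surjectivity forces the localizations of the principal part to be hyperbolic \cite{La1}, characterized surjectivity by the existence of shifted elementary solutions which are analytic on large sets \cite{La2}, and derived inheritance properties \cite{La3}. His characterization involves the whole operator. To our knowledge it has remained open whether surjectivity on a non-convex set is determined by the principal part. For smooth functions the corresponding statement is false (see Example \ref{exa:smooth}).

In this work we show that the answer is positive for every open set $\Omega\subset\R^n$: \emph{if $P$ is surjective on $A(\Omega)$, then so is every operator $Q$ whose principal part vanishes only at complex zeros of the principal part of $P$.} We prove this for systems as well.

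Near a characteristic of constant multiplicity, lower order terms can be removed microlocally by operators of infinite order. This is part of the structure theory of Sato, Kawai and Kashiwara \cite{SKK}, and we use the same elementary mechanism, conjugation by the exponential of a difference of characteristic roots. Where roots cross, there is no way to match those of $P$ with those of $Q$. We therefore stratify the characteristic cone and match the roots along each stratum, up to an order $k=o(\la)$, where $\la$ is a large parameter. This solves $Qu=f$ at a cost $e^{o(\la)}$ and with an error smaller than any exponential. The error cannot be removed by iteration, because each step shrinks the domain of holomorphy. We remove it by proving that $\varprojlim^1$ vanishes on the spaces of germs of solutions of $Qu=0$. The use of this functor in solvability questions goes back to Palamodov and Vogt, and \cite{Wen} gives an account of it.

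Section 2 fixes the notation and states the criterion we use for the vanishing of $\varprojlim^1$. Section 3 shows that approximate solvability is equivalent to surjectivity. Section 4 shows that approximate solvability passes from $P$ to $Q$, and ends with our main result, Theorem \ref{thm:main}. The statement for a single operator is Corollary \ref{cor:scalar}. The last section contains a consequence, an example and a question.

\section{Notation and terminology}

The following conventions are in force throughout.

\begin{itemize}
\item $\Omega\subset\R^n$ is a non-empty open set, and $A=A(\Omega)$ is the space of complex valued real analytic functions on it. The letters $K,K',L,\dots$ denote compact subsets of $\Omega$.
\item A polynomial $P\in\C[\zeta_1,\dots,\zeta_n]$ acts as $P(\partial)$. Using $-i\partial$ instead would change none of the statements.
\item For a row $Q=(Q_1,\dots,Q_q)$ of polynomials we put $Qu=\sum Q_i(\partial)u_i$. If $\fq$ is the ideal generated by the $Q_i$, then $QA^q=\fq A$. We call $Q$, or $\fq$, \emph{surjective} if $\fq A=A$.
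\item $d(x)=\min\{1,\operatorname{dist}(x,\R^n\setminus\Omega)\}$. A \emph{radius} is a continuous function $\rho$ on $\Omega$ with $0<\rho\le d/2$.
\item $B(x,r)$ is the open ball in $\C^n$. For $E\subset\Omega$ we put $E(\rho)=\bigcup_{x\in E}B(x,\rho(x))$, and we also write $K(\delta)$ for small constants $\delta>0$. The sets $\Omega(\rho)$ form a basis of complex neighbourhoods of $\Omega$. Holomorphic extensions of an element of $A$ to balls of this kind agree on overlaps, so they can always be glued.
\item $\cO(U)$ is the Fr\'echet space of holomorphic functions on $U$, and $H^\infty(U)$ is the Banach space of bounded ones.
\item $H(K)$ is the space of germs of holomorphic functions near $K$, and $N(K)$ is the kernel of $Q\colon H(K)^q\to H(K)$. Both are (DFS)-spaces.
\end{itemize}

\paragraph{\textbf{Functional analysis}}
For a projective system $(X_i,\pi_{i,j})$ of vector spaces indexed by the positive integers, $\varprojlim^1X_i=0$ means that $(x_i)\mapsto(x_i-\pi_{i,i+1}x_{i+1})$ maps $\prod X_i$ onto itself. We use the following criterion, which comes from work of Braun and Vogt \cite{BV} and of Frerick and Wengenroth \cite{FW}.

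\begin{thm}[{\cite[Theorem 3.2.18]{Wen}}]\label{thm:wen}
Let $(X_i,\pi_{i,j})$ be a projective system of (DFS)-spaces. Assume that for every $i$ there is $j\ge i$ such that for every $l\ge j$:
\begin{enumerate}
\item $\pi_{i,j}X_j$ lies in the closure of $\pi_{i,l}X_l$;
\item there is a bounded set $B\subset X_i$ such that for every bounded $B'\subset X_j$ there are a bounded $B''\subset X_l$ and $C>0$ with $\pi_{i,j}B'\subset\pi_{i,l}B''+CB$.
\end{enumerate}
Then $\varprojlim^1X_i=0$.
\end{thm}

\begin{rmk}\label{rmk:factor}
Condition (2) holds if $\pi_{i,j}X_j\subset\pi_{i,l}X_l+Y$ for a Banach space $Y$ continuously embedded in $X_i$. Indeed, the right hand side is a countable union of continuous images of Banach spaces, so Grothendieck's factorization theorem applies to each Banach step of $X_j$.
\end{rmk}

\paragraph{\textbf{Asymptotic cones}}
Let $\fp\subset\C[\zeta]$ be an ideal with zero set $V=V(\fp)$. Its \emph{cone} $C(\fp)$ is the common zero set of the principal parts of all the elements of $\fp$. For $V\neq\emptyset$ this is the affine cone over the set of points at infinity of $V$, vertex included, so we also write $C(V)$. Taking cones commutes with finite unions, and it preserves pure dimension. The cone of a principal ideal $(P)$ is the zero set of the principal part of $P$.

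\paragraph{\textbf{Moderate sequences}}
The parameter $\la$ always runs through the positive integers.

\begin{defn}
A sequence $(f_\la)$ in $\cO(U)$ is \emph{moderate on $U$} if, on every compact subset of $U$, it is $O(e^{\ep\la})$ for all $\ep>0$. It is \emph{negligible on $U$} if, on every compact subset, it is $O(e^{-a\la})$ for all $a>0$. We say \emph{near $\Omega$} if this holds on some $\Omega(\rho)$.
\end{defn}

For a diagonal argument we need to treat countably many sequences at once. Let $M$ be the space of double sequences $(f^j_\la)_{j,\la\ge1}$ in $A$ for which there is one radius $\rho$ such that every $(f^j_\la)_\la$ is moderate on $\Omega(\rho)$. Define $M_0\subset M$ in the same way with negligible sequences.

\begin{defn}
The ideal $\fq$, or the row $Q$, is \emph{asymptotically surjective} if $M=\fq M+M_0$.
\end{defn}

\begin{rmk}\label{rmk:ideals}
For any $\C[\zeta]$-module $E$, the property $\fq E=E$ is stable under products of ideals and passes to larger ideals. So it depends only on $V(\fq)$, and it passes to subvarieties and to finite unions. This applies to surjectivity ($E=A$) and to asymptotic surjectivity ($E=M/M_0$).
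\end{rmk}

\section{Derived projective limits of solution spaces}

The aim of this section is to prove that surjectivity and asymptotic surjectivity are equivalent. We begin with the easier implication.

\subsection{Lifting bounded sets}
The next proof follows De Wilde's method of webs \cite{DW}.

\begin{lemma}\label{lemma:lift}
Let $Q$ be surjective and let $B\subset\cO(\Omega(\rho))$ be bounded. Then $B\subset QB'$ for some radius $\rho'$ and some bounded set $B'\subset\cO(\Omega(\rho'))^q$.
\end{lemma}
\begin{proof}
Put $F=\cO(\Omega(\rho))$ and let $(K_i)$ be a compact exhaustion of $\Omega$. Given $\delta_1,\dots,\delta_j$, let $D_j$ be the set of $u\in A^q$ such that $Qu\in F$ and, for each $i\le j$, $u$ extends to $K_i(\delta_i)$ with $|u|\le1/\delta_i$. By Baire's theorem we can choose the $\delta_j$ inductively so that no $QD_j$ is meagre in $F$. These sets are absolutely convex. Hence there is a decreasing basis $(V_j)$ of closed absolutely convex neighbourhoods of $0$ in $F$ with $V_j\subset\overline{QD_j}$.

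By Montel's theorem we may assume that $B_1=B$ is compact and lies in $2^{-1}V_1$. Inductively, compactness gives finite sets $F_j\subset D_j$ and compact sets $B_{j+1}\subset2^{-j-1}V_{j+1}$ with $B_j\subset2^{-j}QF_j+B_{j+1}$. For each $i$, all but finitely many elements of $\bigcup_jF_j$ lie in $D_i$. So all of them are holomorphic and uniformly bounded on some $K_i(\delta_i')$. The sums $\sum2^{-j}u_j$ with $u_j\in F_j$ therefore form a locally bounded set $B'$ on $\bigcup_iK_i(\delta_i')$, and $B\subset QB'$.
\end{proof}

\begin{cor}\label{cor:lift}
If $\fq$ is surjective, then $M=\fq M$.
\end{cor}
\begin{proof}
Let $(f_\la)$ be moderate on $U=\Omega(\rho)$, and let $(E_i)$ be a compact exhaustion of $U$. If $i(\la)\to\infty$ slowly enough, then $\omega_\la=1+\sup_{E_{i(\la)}}|f_\la|$ is $e^{o(\la)}$, and $\{f_\la/\omega_\la\}$ is bounded in $\cO(U)$. Countably many bounded subsets of a Fr\'echet space can be rescaled so that their union is bounded. Now apply Lemma \ref{lemma:lift} and multiply back by the weights.
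\end{proof}

\subsection{Convolution kernels}
We separate frequencies with Dirichlet kernels damped by a Gaussian:
\[
\vp_\la(z)=\prod_{i=1}^n\frac{\sin\la z_i}{\pi z_i}\,e^{-\la z_i^2},\qquad
\vp^\pm_\la=\vp_{\la+1}\pm\vp_\la,\qquad \psi_\la=\vp_\la*\vp_\la .
\]
Convolutions are taken over $\R^n$, so that $\psi_{\la+1}-\psi_\la=\vp^-_\la*\vp^+_\la$. For $x,y\in\R^n$ with $|y|\le1$ we have
\begin{equation}\label{eqn:kernel}
|\vp_\la(x+iy)|\le\la^ne^{\la(2n|y|-|x|^2)},\qquad
|\psi_\la(x+iy)|\le C\la^{2n}e^{\la(2n|y|-|x|^2/2)}.
\end{equation}

\begin{lemma}\label{lemma:kernel}
There is a constant $\kappa=\kappa(n)\in(0,1/(4n)]$ with the following property. Let $f$ be measurable on $\R^n$ with $|f|\le1$. Suppose that $f$ extends holomorphically to $B(x,r)$ with the same bound, where $x\in\R^n$ and $r\le1$. Then
\[
|\vp_\la*f-f|\le Ce^{-\kappa r^2\la}\quad\text{on }B(x,\kappa r^2),
\]
where $C$ depends only on $n$ and on a lower bound for $r$.
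\end{lemma}
\begin{proof}
Take $x=0$ and put $a=r/(2\sqrt n)$. First let $F$ be a function of one variable, holomorphic near $\{|s|\le a\}$. For $|z|\le a^2/100$ consider
\[
\int_{-a}^a\frac{e^{i\la(z-s)}-e^{-i\la(z-s)}}{2\pi i(z-s)}\,e^{-\la(z-s)^2}F(s)\,ds .
\]
Let $\Gamma_\pm$ be the polygon with vertices $-a,\pm ia/2,a$. Move the integral to $\Gamma_-$, and then move its second term to $\Gamma_+$. The residue contributes $F(z)$. For $z=0$, the exponents in the two remaining integrals have real part
\[
\la\bigl(-|\Im s|-(\Re s)^2+(\Im s)^2\bigr)\le-\la a^2/8 .
\]
For the other values of $z$ the real part is at most $-\la a^2/16$. So the integral is $F(z)+O(e^{-\la a^2/16}\sup|F|)$.

Applying this in each variable handles the part of $\vp_\la*f$ which comes from the cube $[-a,a]^n$. By \eqref{eqn:kernel}, the remaining part is $O(e^{-\la a^2/16})$ on $B(0,\kappa r^2)$ if $\kappa$ is small.
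\end{proof}

The lemma covers the case where $f$ vanishes on the real points of $B(x,r)$. Applying it twice shows that $\psi_\la*f\to f$ uniformly on a complex neighbourhood of $x$. We fix the radius
\[
\rho_0=\kappa(d/4)^2 .
\]

\subsection{The vanishing of the derived projective limit}
In this subsection, up to Theorem \ref{thm:criterion}, $Q$ is assumed to be asymptotically surjective. In particular $Q\neq0$.

\begin{lemma}\label{lemma:uniform}
For every $K$ and every radius $\rho$ there are $K'\supset K$ and $\delta>0$ with the following property. Every sequence $(f_\la)$ which is moderate near $\Omega$ and on $K'(\rho)$ can be written as $f_\la=Qu_\la+r_\la$, where $(u_\la)$ is moderate near $\Omega$ and on $K(\delta)$, and $(r_\la)$ is negligible near $\Omega$.
\end{lemma}
\begin{proof}
Otherwise, take a compact exhaustion $(K_j)$ with $K_1\supset K$ and numbers $\delta_j\to0$. For each $j$ choose a counterexample $(f^j_\la)_\la$ for the pair $K_j,\delta_j$, moderate on $\Omega(\sigma_j)$ and on $K_j(\rho)$. There is a radius $\sigma\le\rho$ such that $\sigma\le\sigma_j$ outside $K_j$ for all $j$, since these conditions are locally finite in number. All the counterexamples are moderate on $\Omega(\sigma)$, so together they form an element of $M=\fq M+M_0$. They therefore have approximate solutions on a common $\Omega(\sigma')$. This set contains $K(\delta_j)$ for large $j$, a contradiction.
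\end{proof}

The next lemma replaces moderate solutions by exponentially decreasing ones. Its errors are defined on a neighbourhood which does not depend on the data.

\begin{lemma}\label{lemma:band}
For every $K$ and every radius $\rho$ there are $K'\supset K$ and $a>0$ with the following property. Let $L\supset K$ and put $b=\frac12\min_L\rho_0$. Let $(f_\la)$ be moderate near $\Omega$ and on $K'(\rho)$. Let $\tilde f_\la$ be measurable functions on $\R^n$, equal to $f_\la$ on $L(d/2)\cap\R^n$, with $\sup|\tilde f_\la|\le e^{o(\la)}$. Then there are entire $v_\la$ such that:
\begin{enumerate}
\item $v_\la=O(e^{-a\la})$ on $K(a)$;
\item $v_\la$ decreases exponentially on some complex neighbourhood of $L$;
\item $\vp^-_\la*\tilde f_\la-Qv_\la=O(e^{-b\la})$ on $L(\rho_0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $K'$, $\delta$, $u_\la$ and $r_\la$ from Lemma \ref{lemma:uniform}, with $\delta\le\min_Kd/4$. Let $\chi$ be a test function on $L(d/2)\cap\R^n$ which equals $1$ on $L(d/4)\cap\R^n$. Put $v_\la=\vp^-_\la*(\chi u_\la)$. Lemma \ref{lemma:kernel} gives (2), and it gives (1) with $a=\kappa\delta^2/8$.

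The function in (3) is the convolution of $\vp_\la^-$ with $\tilde f_\la-Q(\chi u_\la)$. On $L(d/4)\cap\R^n$ the latter equals $r_\la$, and by \eqref{eqn:kernel} this part contributes less than any exponential. The remaining part is bounded by $e^{o(\la)}$ and vanishes on the real points of $B(x,d(x)/4)$ for every $x\in L$. Lemma \ref{lemma:kernel} now gives (3).
\end{proof}

We apply this lemma three times. The first two applications solve the equation near compact sets.

\begin{lemma}\label{lemma:semiglobal}
For every $K$ there are $K^+\supset K$ and $\delta,C>0$ such that for every $f\in H^\infty(K^+(\rho_0))$ there is $v\in H^\infty(K(\delta))^q$ with $Qv=f$ near $K$ and $\|v\|\le C\|f\|$.
\end{lemma}
\begin{proof}
Put $\rho_1=\kappa\rho_0^2$ and $\rho_2=\kappa\rho_1^2$. Take $K'$ and $a$ from Lemma \ref{lemma:band} for $K$ and $\rho_2$, and let $L=K^+=K'$. Put $Y_i=H^\infty(L(\rho_i))$. The restriction $Y_0\to Y_1$ is compact.

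Let $f\in Y_1$, extended by zero to the rest of $\R^n$, and fix $0<\ep<\min(a,b)$. The entire functions $f_\la=e^{-\ep\la}\vp^+_\la*f$ are uniformly bounded on $L(\rho_2)$ by Lemma \ref{lemma:kernel}, and on a strip around $\R^n$ by \eqref{eqn:kernel}. Take $v_\la$ from Lemma \ref{lemma:band}, with $\tilde f_\la=f_\la$. Near $K$ we have
\[
f=\psi_1*f+\sum_\la e^{\ep\la}\vp^-_\la*f_\la=Qv+r,
\]
where $v=\sum e^{\ep\la}v_\la\in H^\infty(K(a))^q$ and $r\in Y_0$.

Let $Z$ be the Banach space of pairs $(f,v)\in Y_1\times H^\infty(K(a))^q$ such that $Qv=f$ near $K$. We have shown that the map $Z\times Y_0\to Y_1$, $(f,v,r)\mapsto f+r$, is onto. A compact perturbation of a surjection of Banach spaces has closed range \cite{Sc}, so the projection $Z\to Y_1$ has closed range. This range contains the polynomials, because $Q\neq0$, and hence the entire functions. If $f\in Y_0$, then $\vp_\la*f\to f$ in $Y_1$ by Lemma \ref{lemma:kernel}. So the range contains $Y_0$, and the open mapping theorem gives the estimate.
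\end{proof}

\begin{lemma}\label{lemma:solve}
Every $f\in A$ is of the form $Qu$ near any given $L$. Moreover, for every $K$ there is $K'\supset K$ such that for every $L\supset K$ there is $\delta>0$ with the following property: if $f$ extends to $K'(\rho_0)$, then $u$ can be chosen to extend to $K(\delta)$.
\end{lemma}
\begin{proof}
Take $K'$ and $a$ from Lemma \ref{lemma:band} for $K$ and a radius $\rho$, and suppose that $f$ extends to $K'(\rho)$. Apply that lemma to the constant sequence $f$ and to the compact set $L^+$ given by Lemma \ref{lemma:semiglobal}. Let $\tilde f$ equal $f$ on $L^+(d/2)\cap\R^n$ and $0$ elsewhere. Near $L^+$ we get
\[
f=\vp_1*\tilde f+\sum_\la\vp^-_\la*\tilde f=Qv+r .
\]
Here $v=\sum v_\la$ is holomorphic near $L^+$ and on $K(a)$, and $r\in H^\infty(L^+(\rho_0))$. By Lemma \ref{lemma:semiglobal}, $r=Qv'$ near $L$, where $v'$ is holomorphic on a neighbourhood of $L$ which does not depend on $f$. For the first assertion choose $\rho$ with $f\in\cO(\Omega(\rho))$. For the second choose $\rho=\rho_0$.
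\end{proof}

We can now check the two conditions of Theorem \ref{thm:wen}. For a compact set $K$ we denote by $K^*$ the closure of $K(d/2)\cap\R^n$, which is again compact in $\Omega$.

\begin{prop}\label{prop:bounded}
For every $K$ there is $K''\supset K$ such that for every $L\supset K''$ there is $\delta>0$ with
\[
N(K'')|_K\subset N(L)|_K+\bigl(N(K)\cap H^\infty(K(\delta))^q\bigr).
\]
\end{prop}
\begin{proof}
Take $K'$ from Lemma \ref{lemma:solve} and put $K''=(K')^*$. Represent $v\in N(K'')$ by a bounded function on $\R^n$ with compact support. Let $\chi$ be the characteristic function of $K''$, and put
\[
v_1=\psi_1*v+\sum_\la\vp^+_\la*\bigl(\chi\cdot(\vp^-_\la*v)\bigr),\qquad
v_2=\sum_\la\vp^+_\la*\bigl((1-\chi)\cdot(\vp^-_\la*v)\bigr).
\]
The functions $\vp_\la^-*v$ decrease exponentially on $K''$, so the first series converges on a strip around $\R^n$ by \eqref{eqn:kernel}. The second converges on $K'(\rho_0)$ by Lemma \ref{lemma:kernel}. Near $K'$ we have $v=v_1+v_2$. Hence $Qv_1\in A$ extends to $K'(\rho_0)$, as $-Qv_2$.

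By Lemma \ref{lemma:solve} there is $u$ with $Qu=Qv_1$ near $L$ which extends to $K(\delta)$, with $\delta$ independent of $v$. After decreasing $\delta$, the required decomposition is $v=(v_1-u)+(v_2+u)$.
\end{proof}

\begin{prop}\label{prop:runge}
For every $K$ there is $K''\supset K$ such that, for every $L\supset K''$, the space $N(K'')|_K$ lies in the closure of $N(L)|_K$.
\end{prop}
\begin{proof}
Take $K'$ and $a$ from Lemma \ref{lemma:band} for $K$ and $\rho_0$. Let $K''$ be the union of $(K')^*$ and of those components of $\R^n\setminus(K')^*$ which are relatively compact in $\Omega$. It is a compact subset of $\Omega$. Let $\mu$ be a continuous functional on $H(K)^q$ which vanishes on $N(L)$. By the Hahn--Banach theorem it suffices to show that $\mu$ vanishes on $N(K'')$.

By Lemma \ref{lemma:semiglobal}, a bounded functional $w$ on $H^\infty(L^+(\rho_0))$ is well defined by the rule $w(f)=\mu(v)$, where $Qv=f$ near $L$. Consider the entire functions
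\[
W_\la(y)=w\bigl(\psi_\la(\cdot-y)\bigr).
\]
We claim that they converge uniformly on a complex neighbourhood of any point $y_0\in\R^n\setminus(K')^*$.

Let $b$ be the constant of Lemma \ref{lemma:band} for $L^+$, and fix $0<\ep<\min(a,b)$. Let $D$ be a small closed complex ball around $y_0$, and let $y_\la\in D$ be a maximum point of $|W_{\la+1}-W_\la|$ on $D$. For $x\in K'$ we have $|x-y_0|\ge d(x)/2$ and $2n\rho_0(x)\le d(x)^2/32$. So if $D$ is small enough, \eqref{eqn:kernel} shows that the functions $f_\la=e^{-\ep\la}\vp^+_\la(\cdot-y_\la)$ are uniformly bounded on $K'(\rho_0)$ and on a strip around $\R^n$. With $v_\la$ from Lemma \ref{lemma:band},
\[
(W_{\la+1}-W_\la)(y_\la)=e^{\ep\la}w(\vp^-_\la*f_\la)=e^{\ep\la}\bigl(\mu(v_\la)+O(e^{-b\la})\bigr).
\]
Since $\mu(v_\la)=O(e^{-a\la})$, the claim follows.

The limit $W$ is thus real analytic on $\R^n\setminus(K')^*$. For real $y\notin(L^+)^*$, \eqref{eqn:kernel} shows that $\psi_\la(\cdot-y)\to0$ uniformly on $L^+(\rho_0)$. So $W$ vanishes outside a compact subset of $\Omega$, and by analytic continuation it vanishes outside $K''$.

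Finally let $v\in N(K'')$. Let $\chi$ be a test function which equals $1$ near $K''$ and is supported where $v$ is a solution. Then $Q(\chi v)$ has compact support disjoint from $K''$, and
\[
\mu(v)=\lim_\la\mu\bigl(\psi_\la*(\chi v)\bigr)=\lim_\la w\bigl(\psi_\la*Q(\chi v)\bigr)=\lim_\la\int W_\la\,Q(\chi v)\,dy=0 .\qedhere
\]
\end{proof}

\begin{thm}\label{thm:criterion}
An ideal is surjective if and only if it is asymptotically surjective.
\end{thm}
\begin{proof}
One implication is Corollary \ref{cor:lift}. For the other, let $(K_i)$ be a compact exhaustion of $\Omega$. Propositions \ref{prop:bounded} and \ref{prop:runge}, Remark \ref{rmk:factor} and Theorem \ref{thm:wen} give $\varprojlim^1N(K_i)=0$. Given $f\in A$, Lemma \ref{lemma:solve} provides $u_i$ with $Qu_i=f$ near $K_i$. Choose $v_i\in N(K_i)$ with $v_i-v_{i+1}=u_i-u_{i+1}$ near $K_i$. The germs $u_i-v_i$ glue to a solution on $\Omega$.
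\end{proof}

\section{Independence of the lower order terms}

In this section $\fp$ is a surjective ideal and $\fq$ is an ideal with $C(\fq)\subset C(\fp)$. We show that $\fq$ is asymptotically surjective. The model for the argument is the identity
\[
(h\partial_x-s)\,e^{x(s-t)/h}=e^{x(s-t)/h}\,(h\partial_x-t),\qquad h=1/\la,
\]
in which $s$ and $t$ stand for roots of $\fq$ and $\fp$. The exponential is not moderate, but its Taylor polynomials of degree $o(\la)$ are. The error of truncation is a high power of $s-t$, and we make it harmless by a factor which vanishes on pairs of distinct characteristic roots.

\subsection{Reductions and a stratification}
By Remark \ref{rmk:ideals} we may assume that $\fq$ is prime. Put $m=\dim V(\fq)$. We have $m<n$, because $\fp\neq0$.

\begin{lemma}
There is an algebraic subset $V\subset V(\fp)$ of pure dimension $m$ with $C(\fq)\subset C(V)$.
\end{lemma}
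\begin{proof}
If $m=0$, take any point of $V(\fp)$. Otherwise let $W$ be an irreducible component of $C(\fq)$, and choose an irreducible $V_W\subset V(\fp)$ of least dimension with $W\subset C(V_W)$. Suppose that $\dim V_W>m$. Then some homogeneous polynomial $g$ vanishes on $W$ but on no component of $C(V_W)$. The zero set of $g$ in the projective closure of $V_W$ has pure dimension $\dim V_W-1$, and its part at infinity has smaller dimension. It is therefore the closure of $V_W\cap\{g=0\}$. So the cone of some component of this set contains $W$, against minimality. We take $V=\bigcup_WV_W$.
\end{proof}

By Remark \ref{rmk:ideals} we may replace $\fp$ by the ideal of $V$. After a generic real linear change of coordinates we write $z=(z',z'')$ and, dually, $\eta=(\eta',\eta'')\in\C^m\times\C^{n-m}$, in such a way that $C(\fp)\cap\{\eta'=0\}=\{0\}$.

Let $\fp_h,\fq_h\subset\C[h,\eta]$ be the homogenized ideals, generated by the polynomials $h^{\deg P}P(\eta/h)$ with $P$ in $\fp$ and in $\fq$ respectively. Their zero sets meet $\{h=0\}$ in $C(\fp)$ and $C(\fq)$. The cone $V(\fp_h)$ has pure dimension $m+1$, and its projection to the space of $(h,\eta')$ is a finite branched covering, of degree $\ell$ say. Write the fibre over $(h,\eta')$ as $t^1,\dots,t^\ell\in\C^{n-m}$, where each point is repeated according to its multiplicity, which is positive. Then $|t^a|\le C|(h,\eta')|$. For a polynomial $F(h,\eta',t)$ the trace
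\[
\tau(F)=\sum_{a=1}^\ell F(h,\eta',t^a)
\]
is a polynomial in $(h,\eta')$. The map $\tau$ is $\C[h,\eta']$-linear and vanishes on $\fp_h$. The polynomial $\tau(t^\beta)$ is homogeneous of degree $|\beta|$, and by Cauchy's estimates its coefficients are bounded by $C^{|\beta|+1}$.

We use two further sets of variables $s,t\in\C^{n-m}$.

\begin{lemma}\label{lemma:strata}
There are $g_1,\dots,g_J\in\C[\eta']$ with $g_J=1$, and $e_1,\dots,e_J\in\C[\eta',s,t]$, with the following property. If $g_1(\eta')=\dots=g_{j-1}(\eta')=0$ and if $(\eta',s)$ and $(\eta',t)$ lie in $C(\fp)$, then
\[
e_j(\eta',s,t)=\begin{cases}g_j(\eta')&\text{for }s=t,\\0&\text{for }s\neq t.\end{cases}
\]
\end{lemma}
\begin{proof}
Let $Z\subset\C^m$ be the zero set of the polynomials $g_1,\dots,g_{j-1}$ already chosen. If $Z$ is empty, take $g_j=1$ and $e_j=0$, and stop. Otherwise let $Y$ be the set of the triples $(\eta',s,t)$ in the statement. It is finite over $Z$. Put $Y_0=Y\cap\{s=t\}$, and let $Y_1$ be the closure of $Y\setminus Y_0$.

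The set $Y_0\cap Y_1$ is nowhere dense in $Y_1$, so its dimension is less than $\dim Z$. Hence some $g\in\C[\eta']$ vanishes on it without vanishing identically on $Z$. By the Nullstellensatz, a power $g_j$ of $g$ is a sum $e_j+e_j'$, where $e_j$ vanishes on $Y_1$ and $e_j'$ on $Y_0$. The set $Z$ decreases strictly at each step, so the process ends.
\end{proof}

\subsection{Approximate intertwining operators}
From now on $h$ acts on sequences as multiplication by $1/\la$, and $\eta$ acts as $h\partial$. We put
\[
k=k(\la)=\bigl\lceil\la/\sqrt{\log(\la+1)}\,\bigr\rceil .
\]
Thus $k=o(\la)$, while $h^k$ decreases faster than any exponential. In particular $h^kM\subset M_0$.

\begin{defn}
A sequence of polynomials indexed by $\la$ is \emph{admissible} if the degrees are $O(k)$ and the sums of the absolute values of the coefficients are at most $e^{o(\la)}$.
\end{defn}

Admissible sequences form a ring. It contains $\la$ and the powers of order $O(k)$ of any fixed polynomial. It also contains $\la^l/l!$ for $l=O(k)$, because $\la^l/l!\le(e\la/l)^l$. The ring $\cR$ of admissible sequences in $\eta$ acts on $M$ and on $M_0$. Indeed, in Cauchy's estimate on a polydisc of radius $\ep$, the operator $\eta^\alpha$ costs a factor $(|\alpha|/(\ep\la))^{|\alpha|}$, which is at most $1$ for $|\alpha|=O(k)$ and large $\la$. Multiplication by admissible polynomials in $z$ preserves $M$ too. Note that $\fq M=\fq_hM$.

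Put $\gamma_j=(g_j^k)_\la\in\cR$ and consider the $\cR$-modules
\[
E_j=M\big/\bigl(\fq M+M_0+\gamma_1M+\dots+\gamma_{j-1}M\bigr),\qquad 1\le j\le J .
\]

\begin{lemma}\label{lemma:nilpotent}
A power of $\gamma_j$ annihilates $E_j$.
\end{lemma}
\begin{proof}
Write $g=g_j$ and $e=e_j$. Let $\widetilde M$ be defined like $M$, but with polynomials $\sum s^\alpha t^\beta f_{\alpha\beta}$ of degree $O(k)$ in place of functions. The coefficients $f_{\alpha\beta}$ are required to be moderate on a common $\Omega(\rho)$, uniformly in $\alpha$ and $\beta$. The operators $h$, $\eta$ and $z''$ act on the coefficients. Define
\[
\pi\colon\widetilde M\to E_j,\qquad
\pi\Bigl(\sum s^\alpha t^\beta f_{\alpha\beta}\Bigr)=\sum(\eta'')^\alpha\,\tau(t^\beta)\,f_{\alpha\beta}.
\]
The sum is moderate, by the bounds for $\tau(t^\beta)$ and because it has polynomially many terms. Write $\fp_h(t)$ and $\fq_h(s)$ for the ideals obtained by substituting $t$ and $s$ for $\eta''$. By construction, $\pi$ vanishes on
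\begin{equation}\label{eqn:killed}
(\eta''_i-s_i)\widetilde M,\quad \fp_h(t)\widetilde M,\quad \fq_h(s)\widetilde M,\quad h^k\widetilde M,\quad g_1^k\widetilde M,\ \dots,\ g_{j-1}^k\widetilde M .
\end{equation}

\emph{Step 1: the errors.} Let $I\subset\C[h,\eta',s,t]$ be the ideal generated by $h$, $g_1,\dots,g_{j-1}$, $\fp_h(t)$ and $\fq_h(s)$. Consider the polynomials
\[
a_i=e\cdot(s_i-t_i),\qquad \Pi(h,\eta',s)=\prod_{a=1}^\ell\bigl(g(\eta')-e(\eta',s,t^a)\bigr).
\]
At a zero of $I$ we have $(\eta',s)\in C(\fq)\subset C(\fp)$, so $s$ is one of the $t^a$. By Lemma \ref{lemma:strata}, the $a_i$ and $\Pi$ vanish there. Hence fixed powers of them lie in $I$.

Write these powers in terms of the generators of $I$ and expand their products. A monomial of degree $jk$ in $h,g_1,\dots,g_{j-1}$ is divisible by the $k$-th power of one of them. So there is an integer $\nu$ such that, for $p=\nu k$, the polynomials $\Pi^p$ and $a^\alpha$ with $|\alpha|=p$ are combinations of $h^k,g_1^k,\dots,g_{j-1}^k$ and of generators of $\fp_h(t)$ and $\fq_h(s)$. The coefficients are admissible, uniformly in $\alpha$. By \eqref{eqn:killed},
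\begin{equation}\label{eqn:errors}
\pi(\Pi^pF)=0,\qquad \pi\Bigl(\sum_{|\alpha|=p}e^p(s-t)^\alpha F_\alpha\Bigr)=0
\end{equation}
for $F\in\widetilde M$, and for $F_\alpha\in\widetilde M$ with bounds uniform in $\alpha$.

\emph{Step 2: $\pi$ vanishes on $e^p\widetilde M$.} The proof of Corollary \ref{cor:lift}, applied to all the coefficients at once, gives $\widetilde M=\fp_h\widetilde M$. Modulo the commuting operators $\eta_i''-t_i$ we can replace $\eta''$ by $t$ in the generators of $\fp_h$. Therefore
\begin{equation}\label{eqn:onto}
\widetilde M=\sum_i(\eta_i''-t_i)\widetilde M+\fp_h(t)\widetilde M .
\end{equation}
Put $\theta=\la\,z''\cdot(s-t)$ and $T^\pm=\sum_{l<p}(\pm\theta)^l/l!$. These are admissible sequences of polynomials, and they commute with $\eta'$. Since $[\eta_i'',\theta]=s_i-t_i$, we have
\begin{align*}
T^+(\eta_i''-t_i)&=(\eta_i''-s_i)T^++(s_i-t_i)\frac{\theta^{p-1}}{(p-1)!},\\
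T^+T^-&=1+\sum_{l=p}^{2p-2}c_l\frac{\theta^l}{l!},\qquad|c_l|\le2^l .
\end{align*}
After multiplication by $e^p$, the remainders in both lines are of the type covered by \eqref{eqn:errors}. Given $F\in\widetilde M$, use \eqref{eqn:onto} to write $T^-F=\sum(\eta''_i-t_i)G_i$ modulo $\fp_h(t)\widetilde M$. Then
\[
\pi(e^pF)=\pi(e^pT^+T^-F)=\sum_i\pi\bigl((\eta_i''-s_i)\,e^pT^+G_i\bigr)=0 .
\]

\emph{Step 3: taking norms.} Let $\fa$ be the set of admissible sequences of polynomials in $(h,\eta',s)$ which annihilate $E_j$ once $\eta''$ is substituted for $s$. It is an ideal. By \eqref{eqn:errors} it contains $\Pi^p$. By Step 2 it contains $\tau(e^pb)$ for every admissible $b(\eta',s,t)$.

The binomial formula gives $g^{2p}=e^pb+(g-e)^pb'$ with $b$ and $b'$ admissible. Substituting $t=t^a$ and taking the product, we get
\[
\prod_{a=1}^\ell\bigl(g^{2p}-(e^pb)(t^a)\bigr)=\Pi^p\prod_{a=1}^\ell b'(t^a).
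\]
By Newton's identities the last product is a fixed polynomial in $\tau(b'),\dots,\tau(b'^{\,\ell})$. It is therefore admissible, and the right hand side lies in $\fa$. By the same identities, the left hand side equals $g^{2p\ell}$ modulo admissible multiples of the traces $\tau((e^pb)^l)$ with $1\le l\le\ell$. These lie in $\fa$ too. Hence $g^{2p\ell}\in\fa$, which means that $\gamma_j^{2\nu\ell}E_j=0$.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $\Omega\subset\R^n$ be any open set, and let $\fp,\fq\subset\C[\zeta]$ be ideals with $C(\fq)\subset C(\fp)$. If $\fp A(\Omega)=A(\Omega)$, then $\fq A(\Omega)=A(\Omega)$.
\end{thm}
\begin{proof}
Make the reductions above. Since $\gamma_J=1$, Lemma \ref{lemma:nilpotent} gives $E_J=0$. If $E_{j+1}=E_j/\gamma_jE_j$ vanishes, then $\gamma_j$ is both surjective and nilpotent on $E_j$, so $E_j=0$. By descending induction $E_1=0$. Thus $\fq$ is asymptotically surjective, and Theorem \ref{thm:criterion} applies.
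\end{proof}

\begin{cor}\label{cor:scalar}
Let $\Omega\subset\R^n$ be any open set and let $P$ be a non-zero polynomial. The following conditions are equivalent:
\begin{enumerate}
\item $P(\partial)$ is surjective on $A(\Omega)$;
\item the principal part of $P(\partial)$ is surjective on $A(\Omega)$;
\item every non-elliptic irreducible factor of the principal part is surjective on $A(\Omega)$.
\end{enumerate}
\end{cor}
\begin{proof}
The ideals generated by $P$ and by its principal part have the same cone, so (1) and (2) are equivalent. A product is surjective exactly when its factors are, by Remark \ref{rmk:ideals}. Elliptic operators are surjective on $C^\infty(\Omega)$ \cite{Mal}, and hence on $A(\Omega)$ by analytic regularity.
\end{proof}

For a matrix $P$ of polynomials with $p$ rows and $q$ columns, let $V_P$ be the set of $\zeta\in\C^n$ where the rank of $P(\zeta)$ is less than $p$.

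\begin{cor}\label{cor:matrix}
Let $P$ and $P'$ be matrices of polynomials with $C(V_{P'})\subset C(V_P)$. If $P(\partial)$ is surjective on vectors of real analytic functions on $\Omega$, then so is $P'(\partial)$.
\end{cor}
\begin{proof}
Let $\fa$ be the ideal of $p\times p$ minors of $P$. By Theorem \ref{thm:main} it is enough to show that $P(\partial)\colon A^q\to A^p$ is onto if and only if $\fa A=A$. This is a case of Gruson's theorem on faithful modules, and we recall the argument.

The cokernel of $P(\partial)$ is $F\otimes_{\C[\zeta]}A$, where $F$ is the cokernel of $P$ over $\C[\zeta]$. As $\fa F=0$, it vanishes if $\fa A=A$. Conversely, suppose that $F\otimes A=0$ and $\fa A\ne A$. Let $\fp\supset\fa$ be maximal among the ideals which are not surjective. It is prime, by Remark \ref{rmk:ideals}. The module $F/\fp F$ has positive rank over $\C[\zeta]/\fp$, so it maps onto $\fb/\fp$ for some ideal $\fb\supsetneq\fp$. Tensoring with $A$ gives $\fb A=\fp A$. But $\fb A=A$ by maximality, a contradiction.
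\end{proof}

\section{Conclusions}

Corollary \ref{cor:scalar} reduces real analytic solvability on an arbitrary open set to the case of irreducible homogeneous operators. Any necessary or sufficient condition, such as those of \cite{Kaw}, \cite{Kan} and \cite{La2}, may therefore be tested on these factors one at a time. The corollary does not by itself decide for which open sets a given homogeneous operator is surjective.

Another consequence is that the size of the domain is irrelevant. If $P(\partial)$ is surjective on $A(\Omega)$, then it is surjective on $A(c\,\Omega)$ for every real $c\neq0$, because $P(\zeta)$ and $P(\zeta/c)$ have the same cone.

For overdetermined systems one asks for solutions under the compatibility conditions, that is, for the vanishing of $\operatorname{Ext}^1_{\C[\zeta]}(F,A(\Omega))$ for a finitely generated module $F$. Corollary \ref{cor:matrix} covers the systems with no compatibility conditions. In view of the convex theory of \cite{AN} we ask the following.

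\begin{open}
For an arbitrary open set $\Omega$, does the vanishing of this group depend only on the cones of the associated primes of $F$?
\end{open}

We end with an elementary example which shows that Corollary \ref{cor:scalar} has no analogue for smooth functions.

\begin{exa}\label{exa:smooth}
Let $P(\partial)=\partial_1\partial_2+1$ and $\Omega=\{x\in\R^3:(x_1,x_3)\neq0\}$. Let $u$ be a distribution with compact support such that $P(-\partial)u=0$ over an open set $\omega$ of the $(x_1,x_3)$-plane. On $\omega$, the moments $u_j=\int x_2^ju\,dx_2$ satisfy $u_0=0$ and $u_j=j\,\partial_1u_{j-1}$. They all vanish, so $u=0$ over $\omega$. Together with the theorem of supports, this shows that $\Omega$ is $P$-convex for supports. By Malgrange's theorem \cite{Mal}, $P(\partial)$ is surjective on $C^\infty(\Omega)$.

On the other hand, $\partial_1v=(x_1^2+x_3^2)^{-1}$ has no smooth solution on $\Omega$, because $v(1,0,x_3)-v(-1,0,x_3)$ would be unbounded as $x_3\to0$. So the principal part $\partial_1\partial_2$ is surjective neither on $C^\infty(\Omega)$ nor on $A(\Omega)$. By Corollary \ref{cor:scalar}, $P(\partial)$ is not surjective on $A(\Omega)$ either.
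\end{exa}

\begin{thebibliography}{SKK}

\bibitem[AN]{AN} A. Andreotti, M. Nacinovich, \emph{Analytic convexity and the principle of Phragm\'en--Lindel\"of}, Scuola Normale Superiore, Pisa, 1980.

\bibitem[BV]{BV} R. W. Braun, D. Vogt, \emph{A sufficient condition for $\operatorname{Proj}^1\mathcal X=0$}, Michigan Math. J. 44 (1997), 149--156.

\bibitem[DC]{DC} E. De Giorgi, L. Cattabriga, \emph{Una dimostrazione diretta dell'esistenza di soluzioni analitiche nel piano reale di equazioni a derivate parziali a coefficienti costanti}, Boll. Un. Mat. Ital. (4) 4 (1971), 1015--1027.

\bibitem[DW]{DW} M. De Wilde, \emph{Closed graph theorems and webbed spaces}, Pitman, London, 1978.

\bibitem[FW]{FW} L. Frerick, J. Wengenroth, \emph{A sufficient condition for vanishing of the derived projective limit functor}, Arch. Math. 67 (1996), 296--301.

\bibitem[Ho]{Ho} L. H\"ormander, \emph{On the existence of real analytic solutions of partial differential equations with constant coefficients}, Invent. Math. 21 (1973), 151--182.

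\bibitem[Kan]{Kan} A. Kaneko, \emph{On the global existence of real analytic solutions of linear partial differential equations on unbounded domain}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 32 (1985), 319--372.

\bibitem[Kaw]{Kaw} T. Kawai, \emph{On the global existence of real analytic solutions of linear differential equations I}, J. Math. Soc. Japan 24 (1972), 481--517.

\bibitem[La1]{La1} M. Langenbruch, \emph{Localizations of partial differential operators and surjectivity on real analytic functions}, Studia Math. 140 (2000), 15--40.

\bibitem[La2]{La2} M. Langenbruch, \emph{Characterization of surjective partial differential operators on spaces of real analytic functions}, Studia Math. 162 (2004), 53--96.

\bibitem[La3]{La3} M. Langenbruch, \emph{Inheritance of surjectivity for partial differential operators on spaces of real analytic functions}, J. Math. Anal. Appl. 297 (2004), 696--719.

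\bibitem[Mal]{Mal} B. Malgrange, \emph{Existence et approximation des solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de convolution}, Ann. Inst. Fourier 6 (1956), 271--355.

\bibitem[Pi]{Pi} L. C. Piccinini, \emph{Non surjectivity of the Cauchy--Riemann operator on the space of the analytic functions on $\R^n$. Generalization to the parabolic operators}, Boll. Un. Mat. Ital. (4) 7 (1973), 12--28.

\bibitem[SKK]{SKK} M. Sato, T. Kawai, M. Kashiwara, \emph{Microfunctions and pseudo-differential equations}, Lecture Notes in Math. 287, Springer, 1973, 265--529.

\bibitem[Sc]{Sc} L. Schwartz, \emph{Homomorphismes et applications compl\`etement continues}, C. R. Acad. Sci. Paris 236 (1953), 2472--2473.

\bibitem[Wen]{Wen} J. Wengenroth, \emph{Derived functors in functional analysis}, Lecture Notes in Math. 1810, Springer, 2003.

\end{thebibliography}

\end{document}
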